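\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{Rem*}{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\res}{res}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\msC}{\mathscr{C}}
\newcommand{\msK}{\mathscr{K}}
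\newcommand{\msQ}{\mathscr{Q}}
\newcommand{\msR}{\mathscr{R}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfk}{\mathfrak{k}}
\newcommand{\mfl}{\mathfrak{l}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\un}{\mathbf{1}}

\title{The Plancherel formula for $q$-deformed symmetric spaces $G_{\R}\backslash G_{\C}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected complex semisimple Lie group, and let $G_\theta$ be any of its real forms. For $0<q<1$ we decompose the quasi-regular representation of the complex quantum group $G_q$ on $L^2_q(G_\theta\backslash G)$ into irreducibles, and determine the Fourier transform, the Plancherel measure and the multiplicities. Each conjugacy class of Cartan subgroups of $G_\theta$ contributes one series, and there is a discrete series exactly when $G_\theta$ is split.
\end{abstract}

\maketitle

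\section*{Introduction}

Let $G$ be the complexification of a simply connected compact Lie group $U$, and let $g\mapsto g^*$ be the antiholomorphic extension of the inversion of $U$. An involution $\theta$ of $U$ determines the subgroup $K=U^\theta$ and the real form
\[
G_\theta=\{g\in G\mid \theta(g)^*=g^{-1}\}.
\]
Up to conjugacy all real forms arise in this way. The symmetric space $G_\theta\backslash G$ is a union of compact $U$-orbits. De Commer \cite{DC20} studied $q$-deformations of these orbits, and determined the von Neumann algebra and the invariant state of each. The group $G$ moves the orbits into one another, and the basic problem of harmonic analysis on the space is to decompose the representation of $G$ on $L^2(G_\theta\backslash G)$. Classically this was done by Harinck \cite{Har98}. In this paper we solve the quantum problem for all $U$, all $\theta$ and all $0<q<1$.

We first describe the objects involved. The quantum group $G_q$ is the Drinfeld double of the compact quantum group $U_q$ \cite{PW90,VY20}. Its unitary principal series representations $\Pi_{\mu,t}$ are labelled by a weight $\mu$ and a point $t$ of a maximal torus $T\subseteq U$, up to the Weyl group. The polar decomposition gives $G_\theta\backslash G\cong\mfk\times_KU$, so a representation $V$ of $U$ occurs in $L^2(G_\theta\backslash G)$ with multiplicity space $L^2(\mfk,V)^K$. Under quantization the adjoint orbits in $\mfk$ become the irreducible representations $X$ of Letzter's coideal $U_q(\mfk)$, and the multiplicity space becomes
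\[
\bigoplus_X\Hom_{U_q(\mfk)}(X,X\otimes V).
\]
The summand at $X$ is the contribution of one quantum orbit with its invariant state. Together these spaces form a unitary representation $L^2_q(G_\theta\backslash G)$ of $G_q$, see Definition \ref{DefL2}.

Take $T$ to be $\theta$-stable and maximally split. For a dominant weight $\mu$ with $\theta\mu=-\mu$, let $L_\mu\subseteq U$ be its centralizer, and let $K_\mu=K\cap L_\mu$, with normalized Haar measure $dk$. Then $\mu$ is a character of $L_\mu$, with values $\pm1$ on $K_\mu$. Let $\msC_\mu$ be the set of conjugacy classes of those elements of $K_\mu$ whose centralizer in $K_\mu$ lies in the kernel of $\mu$. If $k\in K_\mu$ is conjugate in $L_\mu$ to $t\in T$, put
\[
\Pi_{\mu,k}=\Pi_{\mu,t},\qquad \delta_\mu(k)=\prod_{(\alpha,\mu)>0}\bigl(1-q^{(\alpha,\mu)}t^{-\alpha}\bigr),
\]
where $\alpha$ runs over the roots.

\begin{Theorem*}[Theorem \ref{TheoMain}, Corollaries \ref{CorCartan} and \ref{CorDiscrete}]
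There is an explicit Fourier transform $e\mapsto\hat e$ which induces a unitary equivalence of $G_q$-representations
\[
L^2_q(G_\theta\backslash G)\cong\bigoplus_{\mu\in P^+,\ \theta\mu=-\mu}\ \int^\oplus_{\msC_\mu}\Pi_{\mu,k}\,dk
\]
and satisfies the Plancherel formula
\[
\|e\|^2=\sum_\mu\int_{K_\mu}\|\hat e(\mu,k)\|^2\,\delta_\mu(k)\,dk.
\]
The decomposition consists of one series for each conjugacy class of Cartan subgroups of $G_\theta$, and the multiplicity along a series is the index of the real Weyl group in the $\theta$-fixed part of the complex Weyl group. There is a discrete series if and only if $G_\theta$ is split, and it is then multiplicity free.
\end{Theorem*}

As an illustration take $G_\theta=SL(3,\R)$, so that $\theta\mu=-\mu$ for all $\mu$. The weight $\mu=0$ contributes a continuous family, indexed by the conjugacy classes of $SO(3)$. If $\mu$ is regular, then $K_\mu$ has order four; we obtain four discrete series representations if $\mu\in2P$, and nothing otherwise. If $\mu$ is $n$ times a fundamental weight, $n\geq1$, then $K_\mu=O(2)$ and $\mu$ restricts to $\det^n$. The rotations contribute a continuous family for every $n$. The reflections form a single class of positive measure, which contributes a discrete series representation when $n$ is even. These last representations have singular $\mu$, and have no counterpart in the classical discrete series.

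The proof needs neither orbital integrals nor a residue calculus. The braiding with an irreducible representation $V_\lambda$ of $U_q$ defines an operator $D_\lambda^-$ which acts on each principal series by a scalar. A matrix coefficient of $D^-_\lambda$ on $L^2_q(G_\theta\backslash G)$ is the trace of an operator on the finite-dimensional space $\Hom(X\otimes V_\lambda,X')$. These intertwiners are determined on the highest weight vector of $V_\lambda$, where the $R$-matrix is diagonal. We can therefore compute the limit of the rescaled trace as $\lambda$ tends to infinity in the direction of $\mu$. On the spectral side the same limit isolates the part of the spectrum with parameter $\mu$, and comparing the two gives the measure.

\begin{Rem*}
\begin{enumerate}
\item When $G_\theta$ is compact the decomposition is elementary. For the group case the Plancherel measure is due to Buffenoir and Roche in rank one \cite{BR99}, and to Voigt and Yuncken in general \cite{VY23}. We compare with their formula in Section \ref{SecGroup}. We do not use it, but we do use the classification of the irreducible representations of $G_q$.
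\item Several of the tools have antecedents. The representation is a unitary version of the full centre of a module category \cite{Dav10}. Studying branching to $K$ through highest weight vectors goes back to Kostant \cite{Kos04}, and in the quantum setting to Letzter \cite{Let00}. The operators $D_\lambda^\pm$ are relatives of the difference operators of Etingof and Varchenko \cite{EV00}. The triangularity of the $R$-matrix is used in a similar way in \cite{EK96}.
\item We work with the standard coideal model, which underlies the definition of the quantum real group in \cite{DC24}. In \cite{DC20} the orbits are presented instead as fibres of a twisted reflection equation algebra. The universal $K$-matrix relates the two presentations, see \cite{DCM20} and \cite[Section 7.2]{DC20}. We neither need nor prove that they agree on every orbit, and we do not treat the degenerate orbits of \cite{DC20}.
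\end{enumerate}
\end{Rem*}

The paper has five sections. The \emph{first} recalls quantum symmetric pairs and proves a stabilization result for restriction to Levi subgroups. The \emph{second} constructs the quasi-regular representation, and identifies certain of its Levi analogues with spaces of twisted class functions. The \emph{third} shows that only unitary principal series can occur. The \emph{fourth} proves the Plancherel formula, and the \emph{fifth} rewrites it in terms of Cartan subgroups.

\section{Quantum symmetric pairs}

\subsection{Quantized enveloping algebras}

Fix a maximal torus $T\subseteq U$, with roots $\Phi\supseteq\Phi^+$, simple roots $\alpha_r$ and fundamental weights $\varpi_r$ for $r\in I$, weight lattice $P\supseteq P^+$ and Weyl group $W$. Let $Q^+$ be the monoid generated by the simple roots, and $\rho=\sum_r\varpi_r$. Fix a $W$-invariant rational inner product on $P$. We write $t^\omega$ for the value of $\omega\in P$ at $t\in T_\C$. For $\gamma\in P\otimes\R$ we define $q^\gamma\in T_\C$ by $(q^\gamma)^\omega=q^{(\gamma,\omega)}$. Inner products on Hilbert spaces are linear in the second variable.

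The Hopf $*$-algebra $U_q(\mfu)$ has generators $E_r,F_r$ and $q^\omega$, $\omega\in P$, with
\[
\Delta(E_r)=E_r\otimes1+q^{\alpha_r}\otimes E_r,\qquad \Delta(F_r)=F_r\otimes q^{-\alpha_r}+1\otimes F_r,\qquad E_r^*=F_rq^{\alpha_r}.
\]
For $S\subseteq I$, let $T\subseteq L_S\subseteq U$ be the Levi subgroup with simple roots $S$, root system $\Phi_S$ and dominant weights $P_S^+$. Let $U_q(\mfl_S)$ be generated by all $q^\omega$ and the $E_r,F_r$ with $r\in S$. Let $\mcC_S$ be the category of its finite-dimensional $*$-representations with weights in $P$. The irreducible objects are the $V^S_\lambda$, $\lambda\in P_S^+$, with unit highest weight vector $\xi_\lambda$ and character $\chi^S_\lambda$. Characters and tensor product multiplicities are the classical ones. If $\omega$ is orthogonal to $\Phi_S$, then $V_\omega^S$ is one-dimensional and we write it as $\C_\omega$. Here and below we drop the index $S$ when $S=I$. For $\lambda\in P^+$ we identify $V^S_\lambda$ with $U_q(\mfl_S)\xi_\lambda\subseteq V_\lambda$. The conjugate $\bar V_\lambda$ has a unit lowest weight vector $\eta_\lambda$ of weight $-\lambda$.

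The braiding of $\mcC$ is $b_{V,Y}=\Sigma\msR\colon V\otimes Y\to Y\otimes V$, where $\Sigma$ is the flip and
\begin{equation}\label{EqR}
\msR=\widetilde\msR\msQ,\qquad \msQ(v\otimes y)=q^{-(\wt v,\wt y)}v\otimes y,\qquad \widetilde\msR^{\pm1}\in 1+\prod_{\beta\in Q^+\setminus\{0\}}U^+_\beta\otimes U^-_{-\beta}.
\end{equation}
Here $U^+$ and $U^-$ are generated by the $E_r$ and the $F_r$ respectively. The operator $\msR^*\msR=\msR_{21}\msR$ acts on $V_\gamma\subseteq V_\kappa\otimes V_\lambda$ by $q^{c_\kappa+c_\lambda-c_\gamma}$, with $c_\gamma=(\gamma,\gamma+2\rho)$. This is largest for $\gamma=\kappa+\lambda$, so
\begin{equation}\label{EqNormR}
\|b_{V_\kappa,V_\lambda}\|=q^{-(\kappa,\lambda)}\leq q^{-|\kappa||\lambda|}.
\end{equation}

\subsection{Coideals}

After a conjugation, $\theta$ is the involution attached to a Satake diagram $(I_\bullet,\tau)$. It preserves $T$ and acts on $P$ as $-w_\bullet\tau$, where $w_\bullet$ is the longest element in the Weyl group of $I_\bullet$. The annihilator of $T^\theta=T\cap K$ in $P$ is
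\[
P_\theta=(1-\theta)P.
\]
Put $B_r=F_r$ for $r\in I_\bullet$, and
\[
B_r=F_r+c_r\,T_{w_\bullet}(E_{\tau(r)})\,q^{-\alpha_r},\qquad r\in I\setminus I_\bullet.
\]
Here $T_{w_\bullet}$ is Lusztig's braid operator, and the $c_r$ are the standard $*$-compatible parameters of \cite{DCNTY19}. Each $c_r$ is a fixed complex number of modulus one times a rational power of $q$.

Call $S\subseteq I$ \emph{admissible} if it is $\tau$-stable and contains $I_\bullet$. It then carries a Satake subdiagram. Let $U_q(\mfk_S)$ be the algebra generated by the $B_r$ with $r\in S$, the $E_r$ with $r\in I_\bullet$, and the $q^\omega$ with $\theta\omega=\omega$. Put $K_S=K\cap L_S$. This group is generated by its identity component and $T^\theta$. At $q=1$, the above $B_r$ and $E_r$ together with the Lie algebra of $T^\theta$ generate its complexified Lie algebra. We use three known facts.

\begin{itemize}
\item[(K1)] $U_q(\mfk_S)$ is a $*$-subalgebra of $U_q(\mfl_S)$, and $\Delta(U_q(\mfk_S))\subseteq U_q(\mfk_S)\otimes U_q(\mfl_S)$ \cite{Let99,Kol14,DCNTY19}.
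\item[(K2)] $V_\lambda$ has a non-zero $U_q(\mfk)$-invariant functional if and only if $\lambda\in P_\theta$ \cite[Theorem 4.3]{Let00}.
\item[(K3)] There are a diagram automorphism $\sigma$ and $U_q(\mfk)$-linear isomorphisms $\msK_{X,Y}\colon X\otimes Y^\sigma\to X\otimes Y$, for $X$ a $U_q(\mfk)$-submodule of an object of $\mcC$ and $Y\in\mcC$. They are natural in $X$ and satisfy
\[
\msK_{X\otimes V,Y}=(1\otimes b_{Y,V})(\msK_{X,Y}\otimes1)(1\otimes b_{V,Y^\sigma}),\qquad V\in\mcC.
\]
This is the universal $K$-matrix \cite{BK19,Kol20}; see \cite{DCNTY19} for the present setting.
\end{itemize}

Conjugation by $t\in T^\theta$ multiplies $B_r$ by $t^{-\alpha_r}$, so $T^\theta$ normalizes $U_q(\mfk_S)$ and preserves its counit.

\begin{Def}
For admissible $S$, the objects of $\mcM_S$ are the subspaces of objects of $\mcC_S$ which are stable under $U_q(\mfk_S)$ and $T^\theta$. The morphism space $\Hom_S(X,X')$ consists of the maps commuting with both.
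\end{Def}

By (K1) this is a semisimple C$^*$-category and a right module category over $\mcC_S$. In particular there is a Frobenius reciprocity $\Hom_S(X\otimes Y,X')\cong\Hom_S(X,X'\otimes\bar Y)$. We write $\un$ for the trivial object. At $q=1$ we obtain the representation category of $K_S$. Restriction gives a functor $\mcM\to\mcM_S$ which is compatible with $\mcC\to\mcC_S$.

Suppose that $\omega\perp\Phi_S$ and $\theta\omega=-\omega$. Then $U_q(\mfk_S)$ lies in a Hopf subalgebra which acts on $\C_\omega$ by the counit. Hence $X\otimes\C_\omega$ is $X$ with the same action of $U_q(\mfk_S)$, and with the action of $T^\theta$ multiplied by the sign character $\omega$. In particular,
\begin{equation}\label{EqTwist}
X\otimes\C_\omega=X\quad\textrm{if }\omega\perp\Phi_S\textrm{ and }\omega\in P_\theta.
\end{equation}

\begin{Lem}\label{LemCyclic}
Let $S$ be admissible, $X\in\mcM_S$ and $\lambda\in P_S^+$.
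\begin{enumerate}
\item $X\otimes V^S_\lambda=U_q(\mfk_S)(X\otimes\xi_\lambda)$.
\item $\Hom_S(V_\lambda^S,\un)$ is one-dimensional if $\lambda\in P_\theta$, and zero otherwise.
\item For $V,V'\in\mcC_S$, the dimension of $\Hom_S(V,V')$ is the number of irreducible summands of $V\otimes\bar V'$ with highest weight in $P_\theta$. It is therefore the same for all $q\in(0,1]$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $V^{(n)}$ be the sum of the weight spaces of $V_\lambda^S$ at weights $\lambda-\beta$ with $\beta$ of height at most $n$. The second leg of $\Delta(B_r)-1\otimes F_r$ involves only $U^+$ and the $q^\omega$. Hence for $x\in X$, $v\in V^{(n)}$ and $r\in S$,
\[
x\otimes F_rv\in B_r(x\otimes v)+X\otimes V^{(n)}.
\]
This gives (1) by induction on $n$.

By (1), an invariant functional is determined by its value at $\xi_\lambda$. This gives the upper bound in (2). Now let $\lambda\in P_\theta$. The weight $\kappa=2n\sum_{r\notin S}\varpi_r$ lies in $P_\theta$, and $\lambda+\kappa\in P^+$ for large $n$. By (K2), $V_{\lambda+\kappa}$ has a non-zero $U_q(\mfk)$-invariant functional. It is unique up to a scalar and does not vanish at $\xi_{\lambda+\kappa}$, so it is also $T^\theta$-invariant. Restricting it to $V^S_{\lambda+\kappa}=V_\lambda^S\otimes\C_\kappa$ and using \eqref{EqTwist} proves (2). Part (3) follows by Frobenius reciprocity, the same argument being valid at $q=1$.
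\end{proof}

The proof also shows that $U_q(\mfk)$-invariant functionals are automatically $T^\theta$-invariant. By Frobenius reciprocity, every $U_q(\mfk)$-linear map between objects of $\mcC$ then commutes with $T^\theta$. So $\mcM$ is the usual category of $U_q(\mfk)$-submodules of objects of $\mcC$, and (K3) applies to it.

In \cite{Let00} the parameter $q$ is an indeterminate, but (K2) holds for each $0<q<1$, cf.\ \cite{DCM20}. Indeed, existence survives specialization, since the rank of a linear system can only drop. Conversely, a non-zero invariant functional does not vanish at $\xi_\lambda$, by Lemma \ref{LemCyclic}(1). The $q^\omega$ then force $\theta\lambda=-\lambda$. If $\theta\alpha_r=-\alpha_r$, then $B_r$ is tridiagonal with zero diagonal on the $\alpha_r$-string through $\xi_\lambda$, which forces $(\lambda,\alpha_r^\vee)$ to be even. These are the classical conditions for $\lambda\in P_\theta$.

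\subsection{Restriction to Levi subgroups}

\begin{Lem}\label{LemStable}
Let $S$ be admissible and $X,X'\in\mcM$. For $\lambda\in P^+$ the restriction map
\[
\Hom(X\otimes V_\lambda,X')\to\Hom_S(X\otimes V_\lambda^S,X')
\]
is injective. It is bijective if, for all $r\notin S$, the number $(\lambda,\alpha_r^\vee)$ exceeds a bound depending only on $X$ and $X'$.
\end{Lem}

\begin{proof}
Injectivity follows from Lemma \ref{LemCyclic}(1). Bijectivity passes to direct summands, so we may assume that $X=V$ and $X'=V'$ are objects of $\mcC$. Put $N=V\otimes\bar V'$. By Lemma \ref{LemCyclic}(3), the two spaces have dimensions
\[
\sum_{\kappa\in P_\theta\cap P^+}[N\otimes V_\lambda:V_\kappa]\qquad\textrm{and}\qquad\sum_{\kappa\in P_\theta\cap P_S^+}[N\otimes V^S_\lambda:V^S_\kappa].
\]
We compute these at $q=1$. By \cite{PRV67}, the multiplicity $[N\otimes V^S_\lambda:V^S_\kappa]$ is the dimension of the space of vectors of weight $\kappa-\lambda$ in $N$ which are killed by $E_r^{(\lambda,\alpha_r^\vee)+1}$ for all $r\in S$. The same holds with $I$ in place of $S$. If $(\lambda,\alpha_r^\vee)$ is large for $r\notin S$, then the conditions for these $r$ are void, and every $\kappa\in P_S^+$ for which $\kappa-\lambda$ is a weight of $N$ is dominant. So the sums agree.
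\end{proof}

\section{The quasi-regular representation}

\subsection{The tube category}

We describe representations of $G_q$ through their multiplicity spaces. The \emph{tube category} $\mcA_S$ has the same objects as $\mcC_S$. The space $\mcA_S(V,V')$ is spanned by the intertwiners
\[
\phi\colon V\otimes Y\to Y\otimes V',\qquad Y\in\mcC_S,
\]
subject to linearity and the relations $(a\otimes1)\psi=\psi(1\otimes a)$ for intertwiners $\psi\colon V\otimes Y\to Y'\otimes V'$ and $a\colon Y'\to Y$. It is thus the direct sum of the above spaces of intertwiners over the irreducible $Y$. Composition and involution are given by
\[
\phi'\circ\phi=(1_Y\otimes\phi')(\phi\otimes1_{Y'}),\qquad
\phi^\dagger=(1_{\bar Y}\otimes1_V\otimes\bar R^*)(1_{\bar Y}\otimes\phi^*\otimes1_{\bar Y})(R\otimes1_{V'}\otimes1_{\bar Y}),
\]
where $R\colon\C\to\bar Y\otimes Y$ and $\bar R\colon\C\to Y\otimes\bar Y$ solve the conjugate equations. Taking $Y$ trivial embeds $\mcC_S$ in $\mcA_S$. Restriction gives a functor $\mcA\to\mcA_S$, which we leave implicit.

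A \emph{unitary $\mcA_S$-module} is a linear $*$-functor $V\mapsto\mcH(V)$ to Hilbert spaces. Unitary representations of $G_q$ are equivalent to unitary $\mcA$-modules, compatibly with weak containment and direct integrals \cite{GJ16,PSV18,NY18}. A representation $\mcH$ of $G_q$ is a representation of $U_q$ with a unitary half-braiding $c_Y\colon Y\otimes\mcH\to\mcH\otimes Y$. The corresponding module is
\[
\mcH(V)=\Hom_{U_q}(\mcH,V),\qquad \phi\cdot\zeta=(\Tr^q_Y\otimes\mathrm{id})\bigl(\phi(\zeta\otimes1)c_Y\bigr),
\]
with $\Tr^q_Y$ the quantum trace. We use the two descriptions interchangeably.

\subsection{Principal series}

For $(\mu,t)\in P\times T_\C$, let $\Pi^S_{\mu,t}(V)=V[-\mu]$ be the weight space of $V$ at $-\mu$. With $\{y_i\}$ an orthonormal basis of weight vectors in $Y$, put
\begin{equation}\label{EqPrinc}
\langle v',\Pi^S_{\mu,t}(\phi)v\rangle=\sum_it^{\wt y_i}\langle y_i\otimes v',\phi(v\otimes y_i)\rangle.
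\end{equation}
This defines an $\mcA_S$-module, whose restriction to $\mcA$ is $\Pi_{\mu,t}=\Pi^I_{\mu,t}$. It is unitary for $t\in T$. To see this, take $R=\sum_i a_i\,\bar y_i\otimes y_i$ and $\bar R=\sum_ia_i^{-1}y_i\otimes\bar y_i$ with $a_i>0$, and note that the $a_i$ cancel in \eqref{EqPrinc} for $\phi^\dagger$.

The $\Pi_{\mu,t}$ are the modules of the principal series of \cite{VY20}. Indeed, a principal series representation is a space of sections $\Gamma\subseteq\mcO_q(U)$, and the counit $\Gamma\to\C$ intertwines the actions of $T$ and of $\mcO_q(U)$ with characters. Composition with the counit identifies $\Hom_{U_q}(V,\Gamma)$ with the dual of a weight space of $V$, and turns the tube action into the transpose of \eqref{EqPrinc}. The quantum trace absorbs the shift by $2\rho$ in \cite{VY20}, so the unitary principal series corresponds to $t\in T$.

We use the following results, which rest on work of Joseph and Letzter. See \cite[Chapter 6]{VY20}, and also \cite{Ara17} and \cite[Section 3]{VY23}.

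\begin{Theorem}\label{TheoVY}
\begin{enumerate}
\item The full group C$^*$-algebra of $G_q$ is of type I, and irreducible unitary representations have finite-dimensional multiplicity spaces. Each of them is, for some $(\mu,t)\in P\times T_\C$, a subquotient of $\Pi_{\mu,t}$ which contains the irreducible representation of $U_q$ with extremal weight $-\mu$.
\item For $t\in T$ the representation $\Pi_{\mu,t}$ is irreducible. Two such representations are equivalent if and only if their parameters are $W$-conjugate.
\end{enumerate}
\end{Theorem}

For $Y\in\mcC$, the braiding gives two elements of each $\mcA(V,V)$,
\[
D_Y^+=b_{V,Y},\qquad D_Y^-=b_{Y,V}^{-1}.
\]
We write $D_\lambda^\pm$ when $Y=V_\lambda$. Only the factor $\msQ$ of \eqref{EqR} contributes to \eqref{EqPrinc}, so
\begin{equation}\label{EqCentral}
\Pi_{\mu,t}(D^\pm_Y)=\chi_Y(tq^{\pm\mu}).
\end{equation}

\subsection{Construction of $L^2_q(G_\theta\backslash G)$}

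Let $S$ be admissible and $V\in\mcC_S$. Let $\mcH^c_S(V)$ be the vector space spanned by symbols $[e]$, linear in $e\in\Hom_S(X,X\otimes V)$ for $X\in\mcM_S$, subject to
\begin{equation}\label{EqTraceRel}
[(a\otimes1)f]=[fa],\qquad a\in\Hom_S(X,X'),\ f\in\Hom_S(X',X\otimes V).
\end{equation}
By semisimplicity,
\[
\mcH_S^c(V)=\bigoplus_{X\in\Irr\mcM_S}\Hom_S(X,X\otimes V).
\]
We declare the summands orthogonal, and put $\langle e',e\rangle=e'^*e\in\End_S(X)=\C$ on each. Let $\mcH_S(V)$ be the completion. The formula
\[
\phi[e]=[(1_X\otimes\phi)(e\otimes1_Y)]
\]
respects \eqref{EqTraceRel} and the relations of $\mcA_S$, and makes $\mcH^c_S$ an $\mcA_S$-module.

\begin{Lem}\label{LemUnitary}
Let $\phi\colon V\otimes Y\to Y\otimes V'$ be an intertwiner.
\begin{enumerate}
\item For all $X,X'\in\mcM_S$, $e\in\Hom_S(X,X\otimes V)$ and $e'\in\Hom_S(X',X'\otimes V')$, the number $\langle[e'],\phi[e]\rangle$ is the ordinary trace of the linear map
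\[
\Gamma\colon\Hom_S(X\otimes Y,X')\to\Hom_S(X\otimes Y,X'),\qquad \Gamma(s)=e'^*(s\otimes1_{V'})(1_X\otimes\phi)(e\otimes1_Y).
\]
\item The operator $\phi\colon\mcH_S(V)\to\mcH_S(V')$ has norm at most $\dim(Y)\|\phi\|$.
\item $\mcH_S$ is a unitary $\mcA_S$-module.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), it suffices to treat $\phi=1$ and to apply the result to $X\otimes Y$. By cyclicity, the trace of $s\mapsto e'^*(s\otimes1)e$ depends only on $[e]$ and $[e']$. For irreducible $X$ and $X'$ it is the inner product, by Schur's lemma.

For irreducible $X,X'$ put $n_{X,X'}=\dim\Hom_S(X\otimes Y,X')$. The $(X',X)$-block of $\phi$ is a sum of $n_{X,X'}$ compressions of $(1\otimes\phi)(e\otimes1)$ by isometries, so it has norm at most $n_{X,X'}\|\phi\|$. Frobenius reciprocity gives
\[
\sum_{X'}n_{X,X'}\dim X'=\dim X\dim Y,\qquad \sum_Xn_{X,X'}\dim X=\dim X'\dim Y.
\]
Now (2) follows from the Schur test.

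For (3), consider the antilinear bijection
\[
\Hom_S(X\otimes Y,X')\to\Hom_S(X'\otimes\bar Y,X),\qquad s\mapsto s^\flat=(1_X\otimes\bar R^*)(s^*\otimes1_{\bar Y}).
\]
Let $\Gamma^\dagger$ be the map from (1) whose trace is $\langle[e],\phi^\dagger[e']\rangle$. By the conjugate equations, both $\Gamma^\dagger(s^\flat)$ and $\Gamma(s)^\flat$ are equal to
\[
e^*(1_X\otimes1_V\otimes\bar R^*)(1_X\otimes\phi^*\otimes1_{\bar Y})(s^*\otimes1_{V'}\otimes1_{\bar Y})(e'\otimes1_{\bar Y}).
\]
Hence $\Tr\Gamma^\dagger=\overline{\Tr\Gamma}$.
\end{proof}

\begin{Def}\label{DefL2}
The \emph{quasi-regular representation} $L^2_q(G_\theta\backslash G)$ is the unitary representation of $G_q$ associated to $\mcH=\mcH_I$.
\end{Def}

By \cite{DCY13}, each $X\in\Irr\mcM$ determines an ergodic action of $U_q$ on a $*$-algebra
\[
\mcO_q(O_X)=\bigoplus_{\lambda\in P^+}\Hom(X\otimes V_\lambda,X)\otimes V_\lambda,
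\]
with $\mcO_q(O_{\un})=\mcO_q(K\backslash U)$. These are the quantum orbits. As a representation of $U_q$, our space is the direct sum of the GNS-spaces of their invariant states.

Restriction defines a map $\res\colon\mcH^c(V)\to\mcH^c_S(V)$, $[e]\mapsto[e]$, which commutes with the action of $\mcA$.

\subsection{Twisted class functions}\label{SecClass}

For $\mu\in P^+$ put $S(\mu)=\{r\in I\mid(\mu,\alpha_r)=0\}$ and $L_\mu=L_{S(\mu)}$, and let $W_\mu$ be the stabilizer of $\mu$. We identify $C(T/W_\mu)$ with the continuous class functions on $L_\mu$. The span $R(L_\mu)$ of the irreducible characters is dense in it.

In this subsection assume that $\theta\mu=-\mu$, and put $S=S(\mu)$. Since $\theta$ fixes the roots in $I_\bullet$, we have $I_\bullet\subseteq S$. Then $\tau\mu=\mu$, so $S$ is admissible. Write $K_\mu=K_S$ and
\[
\mcT_\mu=\mcH_S(\C_{-\mu}).
\]
For $Y\in\mcC_S$ the flip $\C_{-\mu}\otimes Y\to Y\otimes\C_{-\mu}$ is an intertwiner. By Schur's lemma, the flips for irreducible $Y$ form a basis of $\mcA_S(\C_{-\mu},\C_{-\mu})$. Sending such a flip to $\chi_Y$ gives an isomorphism of $*$-algebras
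\begin{equation}\label{EqCorner}
\mcA_S(\C_{-\mu},\C_{-\mu})\cong R(L_\mu),
\end{equation}
under which $\Pi^S_{\mu,t}$ becomes evaluation at $t$. In particular $R(L_\mu)$ acts on $\mcT_\mu$. Put
\[
L^2(K_\mu)^\mu=\{f\in L^2(K_\mu,dk)\mid f(hkh^{-1})=\mu(h)f(k)\textrm{ for all }h\in K_\mu\}.
\]

\begin{Prop}\label{PropClass}
There is a unitary $\mcT_\mu\cong L^2(K_\mu)^\mu$ under which $R(L_\mu)$ acts by multiplication.
\end{Prop}

\begin{proof}
The space $\Hom_S(X,X\otimes\C_{-\mu})$ consists of the operators $u$ on $X$ which commute with $U_q(\mfk_S)$ and satisfy $tut^{-1}=t^\mu u$ for $t\in T^\theta$. It is closed under adjoints. If $X$ is irreducible, it is either zero or spanned by a selfadjoint unitary $u_X$, unique up to sign. The $[u_X]$ form an orthonormal basis of $\mcT_\mu$. By Lemma \ref{LemUnitary}(1),
\begin{equation}\label{EqInteger}
\langle[u_{X'}],\chi_Y[u_X]\rangle=\Tr\bigl(s\mapsto u_{X'}\,s\,(u_X\otimes1_Y)\bigr),\qquad s\in\Hom_S(X\otimes Y,X').
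\end{equation}
This is the trace of an involution, hence an integer.

Now let $q$ vary over a compact interval $[q_0,1]$. By \cite[Lemma 1.1]{NT11}, each object of $\mcC_S$ can be realized on a fixed Hilbert space with fixed weight spaces, in such a way that the generators depend continuously on $q$. The spaces $\Hom_S(V,V')$ are then the solution spaces of continuous families of linear equations. They have constant dimension by Lemma \ref{LemCyclic}(3), so they form vector bundles.

A continuous family of finite-dimensional C$^*$-algebras of constant dimension over an interval is trivial. Hence every projection in $\End_S(V)$, at any value of $q$, extends to a continuous family of projections. The morphism spaces between the resulting families of objects are again vector bundles. Irreducibility and equivalence are thus preserved, and we obtain a bijection $\Irr\mcM_S\cong\Irr K_\mu$. The spaces $\Hom_S(X,X\otimes\C_{-\mu})$ are vector bundles too, so the $u_X$ can be chosen continuously. The integers \eqref{EqInteger} are then independent of $q$. Matching the bases $[u_X]$ gives an $R(L_\mu)$-linear unitary from $\mcT_\mu$ onto its counterpart at $q=1$.

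At $q=1$, send $[u]$ to the function $k\mapsto\Tr_X(uk)$. By the Peter--Weyl theorem this is a unitary onto $L^2(K_\mu)^\mu$, and it sends $\chi_Y[u]=[u\otimes1_Y]$ to $k\mapsto\chi_Y(k)\Tr_X(uk)$.
\end{proof}

We identify $\mcT_\mu$ with $L^2(K_\mu)^\mu$ by the unitary just constructed. The functional $\eta_\mu^*\colon\bar V_\mu\to\C_{-\mu}$ is a morphism in $\mcC_S$, so we can make the following definition.

\begin{Def}\label{DefFourier}
The \emph{Fourier transform on the minimal type} is
\[
F_\mu\colon\mcH^c(\bar V_\mu)\to L^2(K_\mu)^\mu,\qquad F_\mu[e]=\eta_\mu^*\cdot\res[e]=[(1\otimes\eta_\mu^*)e].
\]
\end{Def}

\section{The support of the quasi-regular representation}

\begin{Lem}\label{LemK}
On $\mcH$ we have $D_Y^-=D^+_{Y^\sigma}$ for all $Y\in\mcC$.
\end{Lem}

\begin{proof}
Let $e\in\Hom(X,X\otimes V)$. Naturality in (K3) gives $(e\otimes1)\msK_{X,Y}=\msK_{X\otimes V,Y}(e\otimes1)$, that is,
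\[
(1\otimes b_{Y,V}^{-1})(e\otimes1_Y)=(\msK_{X,Y}\otimes1_V)(1\otimes b_{V,Y^\sigma})(e\otimes1_{Y^\sigma})\msK_{X,Y}^{-1}.
\]
Take classes and use \eqref{EqTraceRel}.
\end{proof}

\begin{Lem}\label{LemGrowth}
Let $z=t_0q^\gamma$ with $t_0\in T$ and $\gamma\in P\otimes\R$, and let $c\geq0$. If $|\chi_\lambda(z)|\leq\dim(V_\lambda)q^{-c|\lambda|}$ for all $\lambda\in P^+$, then $|\gamma|\leq c$.
\end{Lem}

\begin{proof}
Fix $\omega\in P$. By Weyl's character formula, the function $z\mapsto\sum_{w\in W}z^{nw\omega}$ is a signed sum of at most $|W|$ characters $\chi_\lambda$, each with $|\lambda|\leq n|\omega|+2|\rho|$. Its value at $z$ is thus bounded by a polynomial in $n$ times $q^{-nc|\omega|}$. For any finite list of complex numbers one has $\limsup_n|\sum_ia_i^n|^{1/n}=\max_i|a_i|$. Hence $q^{(\gamma,\omega)}=|z^\omega|\leq q^{-c|\omega|}$. As $\omega$ is arbitrary, the lemma follows.
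\end{proof}

\begin{Prop}\label{PropSupport}
Every irreducible representation weakly contained in $\mcH$ is of the form $\Pi_{\mu,t}$ with $\mu\in P^+$, $t\in T$ and $t^{2\mu}=1$.
\end{Prop}

\begin{proof}
Choose $(\mu,t)$ as in Theorem \ref{TheoVY}(1), and write $t=t_0q^\gamma$ with $t_0\in T$. The representation contains a type $V_\kappa$ with $|\kappa|=|\mu|$. Applying \eqref{EqCentral}, Lemma \ref{LemUnitary}(2) and \eqref{EqNormR} to this type, we find
\[
|\chi_\lambda(tq^\mu)|\leq\dim(V_\lambda)\,q^{-|\mu||\lambda|},\qquad\lambda\in P^+.
\]
So $|\gamma+\mu|\leq|\mu|$ by Lemma \ref{LemGrowth}.

By Lemma \ref{LemK} and \eqref{EqCentral}, there is an isometry $w\in W\sigma^{\pm1}$ of $P$ with $w(tq^\mu)=tq^{-\mu}$. This means that $wt_0=t_0$ and $w(\gamma+\mu)=\gamma-\mu$. Thus $|\gamma-\mu|=|\gamma+\mu|\leq|\mu|$, and the parallelogram law gives $\gamma=0$. Now $w\mu=-\mu$ and $wt=t$, whence $t^{2\mu}=1$. By Theorem \ref{TheoVY}(2) the representation is all of $\Pi_{\mu,t}$, and we may conjugate $\mu$ into $P^+$.
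\end{proof}

As $G_q$ is of type I, we obtain a decomposition
\begin{equation}\label{EqAbstract}
\mcH=\bigoplus_{\mu\in P^+}\mcH^\mu,\qquad \mcH^\mu\cong\int^\oplus_{T/W_\mu}\Pi_{\mu,t}\otimes\mcN_{\mu,t}\,dm_\mu(t),
\end{equation}
with multiplicity Hilbert spaces $\mcN_{\mu,t}$ and measures $m_\mu$ concentrated on $\{t^{2\mu}=1\}$. Here we fix Borel sections $T/W_\mu\to T$. Since $\Pi_{\mu,t}(\bar V_\mu)=\C\eta_\mu$, we have
\[
\mcN_\mu:=\mcH^\mu(\bar V_\mu)=\int^\oplus_{T/W_\mu}\mcN_{\mu,t}\,dm_\mu(t).
\]
This is a module over $C(T/W_\mu)$, and it determines $\mcH^\mu$. Indeed $\mcH^\mu(V)=V[-\mu]\otimes\mcN_\mu$, with $x\in\mcA(V,V')$ acting by the matrix of functions $t\mapsto\Pi_{\mu,t}(x)$. Let $p_\mu$ be the orthogonal projection of $\mcH(\bar V_\mu)$ onto $\mcN_\mu$.

\section{The Plancherel formula}

\subsection{Two computations of a limit}

Fix $\mu\in P^+$, and put $S=S(\mu)$ and $\eta=\eta_\mu$. Define the nowhere vanishing function $\delta_\mu\in C(T/W_\mu)$ by
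\[
\delta_\mu(t)=\prod_{\alpha\in\Phi^+\setminus\Phi_S}\bigl(1-q^{(\alpha,\mu)}t^{-\alpha}\bigr).
\]
Fix also $\lambda\in P_S^+$ and put $\lambda_n=\lambda+2n\mu$. This weight is dominant for large $n$.

\begin{Prop}\label{PropSpectral}
On $\mcH(\bar V_\mu)$ we have, in norm,
\[
\lim_{n\to\infty}q^{(\lambda_n,\mu)}D^-_{\lambda_n}=\chi^S_\lambda\,\delta_\mu^{-1}\,p_\mu.
\]
\end{Prop}

\begin{proof}
The space $\mcH^{\mu'}(\bar V_\mu)$ is zero unless $\mu'$ is a dominant weight of $V_\mu$. By \eqref{EqCentral}, the operator acts on it as multiplication by $q^{(\lambda_n,\mu)}\chi_{\lambda_n}(tq^{-\mu'})$.

If $\mu'\neq\mu$, then $(\mu,\mu-\mu')>0$. The function is bounded by $\dim(V_{\lambda_n})q^{(\lambda_n,\mu-\mu')}$, which tends to zero.

If $\mu'=\mu$, then $t^{2\mu}=1$ almost everywhere, and the function equals
\[
\sum_{\beta\in Q^+}\dim V_{\lambda_n}[\lambda_n-\beta]\;t^{\lambda-\beta}q^{(\beta,\mu)}.
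\]
The module $V_{\lambda_n}$ is a quotient of the generalized Verma module induced from $V^S_{\lambda_n}$. The multiplicity of $\lambda_n-\beta$ in the latter does not depend on $n$. For fixed $\beta$ and large $n$ the two multiplicities agree, since the kernel is generated in the weights $\lambda_n-((\lambda_n,\alpha_r^\vee)+1)\alpha_r$, $r\notin S$. The corresponding series for the generalized Verma module converges absolutely, since $(\alpha,\mu)>0$ for $\alpha\in\Phi^+\setminus\Phi_S$. Its sum is $\chi_\lambda^S(t)\delta_\mu(t)^{-1}$. By dominated convergence this is the limit, uniformly in $t$.
\end{proof}

\begin{Prop}\label{PropGeometric}
For $e,e'\in\mcH^c(\bar V_\mu)$ we have
\[
\lim_{n\to\infty}q^{(\lambda_n,\mu)}\langle e',D^-_{\lambda_n}e\rangle=
\begin{cases}\langle F_\mu e',\chi_\lambda^SF_\mu e\rangle&\textrm{if }\theta\mu=-\mu,\\ 0&\textrm{otherwise.}\end{cases}
\]
\end{Prop}

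\begin{proof}
Write $V=\bar V_\mu$. We may take $e\in\Hom(X,X\otimes V)$ and $e'\in\Hom(X',X'\otimes V)$. By Lemma \ref{LemUnitary}(1), $\langle e',D^-_{\lambda_n}e\rangle$ is the trace on $\Hom(X\otimes V_{\lambda_n},X')$ of
\[
\Gamma_n(s)=e'^*(s\otimes1)(1\otimes\phi_n)(e\otimes1),\qquad \phi_n(v\otimes y)=\msQ^{-1}\widetilde\msR^{-1}(y\otimes v).
\]

Suppose that $\theta\mu\neq-\mu$. Then $\mu$ has infinite order as a character of $T^\theta$. For large $n$, the spaces $X\otimes\xi_{\lambda_n}$ and $X'$ have no character of $T^\theta$ in common. So $\Hom(X\otimes V_{\lambda_n},X')=0$ by Lemma \ref{LemCyclic}(1), and the limit is zero.

Suppose that $\theta\mu=-\mu$. Then $2\mu\in P_\theta$. We identify $V_{\lambda_n}^S=V^S_\lambda\otimes\C_{2n\mu}$ with $V_\lambda^S$ as a vector space, which preserves the action of the $E_r$ with $r\in S$. By Lemma \ref{LemStable} and \eqref{EqTwist}, restriction gives for large $n$ an isomorphism
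\begin{equation}\label{EqIdent}
\Hom(X\otimes V_{\lambda_n},X')\cong\Hom_S(X\otimes V_\lambda^S,X').
\end{equation}

The space $U_\beta^+$ kills $V^S_{\lambda_n}\subseteq V_{\lambda_n}$ unless $\beta$ is a sum of roots in $\Phi_S$. Hence $\phi_n$ maps $V\otimes V^S_{\lambda_n}$ into $V_{\lambda_n}^S\otimes V$. On this subspace only $\msQ^{-1}$ depends on $n$, so the restriction of $\phi_n$ is
\[
(1\otimes q^{2n\mu})\psi,\qquad \psi\colon V\otimes V_\lambda^S\to V^S_\lambda\otimes V,
\]
with $\psi$ independent of $n$. We have $\eta^*F_r=0$ for $r\in S$, and all weights of $V^S_\lambda$ have the same inner product with $\mu$. Therefore
\begin{equation}\label{EqPsi}
(1\otimes\eta^*)\psi(v\otimes y)=q^{-(\lambda,\mu)}\eta^*(v)\,y.
\end{equation}

Under \eqref{EqIdent}, the operator $q^{(\lambda_n,\mu)}\Gamma_n$ thus becomes
\[
s\mapsto q^{(\lambda,\mu)}e'^*\bigl(s\otimes q^{2n(\mu,\mu)}q^{2n\mu}\bigr)(1\otimes\psi)(e\otimes1),
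\]
acting on a fixed finite-dimensional space. Every weight $\omega\neq-\mu$ of $V$ satisfies $(\mu,\mu+\omega)>0$. So the operator $q^{2n(\mu,\mu)}q^{2n\mu}$ on $V$ converges to $\eta\eta^*$. By \eqref{EqPsi}, the limit of $q^{(\lambda_n,\mu)}\Gamma_n$ is
\[
s\mapsto e_0'^*\,s\,(e_0\otimes1),\qquad e_0=(1\otimes\eta^*)e,\quad e_0'=(1\otimes\eta^*)e'.
\]
By Lemma \ref{LemUnitary}(1), now applied to $\mcH_S$, its trace is $\langle[e_0'],\chi_\lambda^S[e_0]\rangle$.
\end{proof}

Suppose that $\theta\mu=-\mu$. Then $\delta_\mu$ is strictly positive on $K_\mu$. Indeed, for $j>0$ let $\mfg_j$ be the sum of the root spaces with $(\alpha,\mu)=j$. The conjugation of the Lie algebra of $G$ with respect to $G_\theta$ preserves $\mfg_j$ and commutes with $K_\mu$. So for $k\in K_\mu$ the determinant of $1-q^j\Ad(k)^{-1}$ on $\mfg_j$ is real, and it is positive as $q^j<1$. The product of these determinants is $\delta_\mu(k)$. We write $L^2(K_\mu,\delta_\mu)^\mu$ for the space $L^2(K_\mu)^\mu$ with the equivalent inner product given by the measure $\delta_\mu(k)\,dk$.

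\begin{Cor}\label{CorIsometry}
If $\theta\mu\neq-\mu$, then $\mcH^\mu=0$. If $\theta\mu=-\mu$, then $p_\mu e\mapsto F_\mu e$ extends to a $C(T/W_\mu)$-linear isometry
\[
J_\mu\colon\mcN_\mu\to L^2(K_\mu,\delta_\mu)^\mu.
\]
\end{Cor}

\begin{proof}
In the first case, the two propositions with $\lambda=0$ give $\delta_\mu^{-1}p_\mu=0$. In the second case they give
\[
\langle p_\mu e',f\,p_\mu e\rangle=\int_{K_\mu}f(k)\,\overline{F_\mu e'(k)}\,F_\mu e(k)\,\delta_\mu(k)\,dk
\]
for $f=\chi_\lambda^S\delta_\mu^{-1}$, and hence by density for all $f\in C(T/W_\mu)$. So $J_\mu$ is a well-defined isometry with $J_\mu^*fJ_\mu=f$ for all $f$. Expanding $\|fJ_\mu\zeta-J_\mu f\zeta\|^2$ shows that it is zero.
\end{proof}

\subsection{Surjectivity}

\begin{Prop}\label{PropOnto}
If $\theta\mu=-\mu$, then $J_\mu$ is surjective.
\end{Prop}

\begin{proof}
Let $\mathcal R\subseteq\mcT_\mu$ be the range of $J_\mu$. It is closed and stable under $C(T/W_\mu)$.

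\textbf{Claim.} For every $V\in\mcC$, every morphism $y\colon V\to\C_{-\mu}$ in $\mcC_S$ and every $e\in\mcH^c(V)$, we have $y\cdot\res(e)\in\mathcal R$.

For $z\in\mcA_S(V,\C_{-\mu})$ and $t\in T$, write $z(t)=\Pi^S_{\mu,t}(z)$. This is a functional on $V[-\mu]$. Under \eqref{EqCorner}, the element $z\circ z'^\dagger$ is the $W_\mu$-invariant function $t\mapsto z(t)z'(t)^*$. By Proposition \ref{PropClass} and the C$^*$-identity, we have for finitely many such $z_i$ and $f_i\in C(T/W_\mu)$ that
\begin{equation}\label{EqNormEst}
\Bigl\|\sum_if_iz_i\colon\mcH_S(V)\to\mcT_\mu\Bigr\|\leq\sup_{t\in T}\Bigl\|\sum_if_i(t)z_i(t)\Bigr\|.
\end{equation}

Fix $\varepsilon>0$ and $t_0\in T$. As $\Pi_{\mu,t_0}$ is irreducible, there is $x\in\mcA(V,\bar V_\mu)$ with $\eta^*\Pi_{\mu,t_0}(x)=y(t_0)$. The function $t\mapsto\|(y-\eta^*x)(t)\|$ is continuous and $W_\mu$-invariant, and it vanishes at $t_0$. By compactness we find finitely many $x_i\in\mcA(V,\bar V_\mu)$ and a partition of unity $f_i$ on $T/W_\mu$ such that $\|(y-\eta^*x_i)(t)\|\leq\varepsilon$ on the support of $f_i$. We have $\eta^*x_i\cdot\res(e)=F_\mu(x_ie)$. So \eqref{EqNormEst} gives
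\[
\Bigl\|y\cdot\res(e)-\sum_if_iF_\mu(x_ie)\Bigr\|\leq\varepsilon\|\res(e)\|.
\]
The sum lies in $\mathcal R$, and the claim follows.

Now let $X\in\mcM$ and $u\in\Hom_S(X,X\otimes\C_{-\mu})$. By Lemma \ref{LemStable}, after taking adjoints or applying Frobenius reciprocity, the maps
\begin{align*}
\Hom(X,X\otimes V_{m\mu})&\to\Hom_S(X,X\otimes\C_{m\mu}),& e&\mapsto(1\otimes\xi_{m\mu}^*)e,\\
\Hom(X,X\otimes\bar V_{m\mu})&\to\Hom_S(X,X\otimes\C_{-m\mu}),& e&\mapsto(1\otimes\eta_{m\mu}^*)e
\end{align*}
are surjective for large $m$. In view of \eqref{EqTwist}, we can for large $n$ lift $u$ to $e_1\colon X\to X\otimes\bar V_{(2n+1)\mu}$, and lift $1_X$ to $e_2\colon X\to X\otimes V_{2n\mu}$. Put
\[
V=\bar V_{(2n+1)\mu}\otimes V_{2n\mu},\qquad e=(e_1\otimes1)e_2,\qquad y=\eta^*_{(2n+1)\mu}\otimes\xi^*_{2n\mu}.
\]
Then $(1\otimes y)e=u$, so $[u]\in\mathcal R$ by the claim.

Every irreducible object of $\mcC_S$ occurs in the restriction of an object of $\mcC$. Hence every irreducible object of $\mcM_S$ is a summand of the restriction of some $X\in\mcM$. The classes $[u]$ considered above therefore span a dense subspace of $\mcT_\mu$.
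\end{proof}

\subsection{The main theorem}

For $k\in K_\mu$, let $\Pi_{\mu,k}=\Pi_{\mu,t}$, where $t\in T$ is the chosen representative of the $L_\mu$-conjugacy class of $k$. Recall the set $\msC_\mu$ from the introduction. It carries the image of Haar measure.

\begin{Theorem}\label{TheoMain}
Let $V\in\mcC$ and $e\in\mcH^c(V)$. For each $\mu\in P^+$ with $\theta\mu=-\mu$ there is a function $\hat e(\mu,\cdot)\colon K_\mu\to V[-\mu]$, unique almost everywhere, such that
\begin{equation}\label{EqFourier}
\langle\eta_\mu,\Pi_{\mu,k}(x)\,\hat e(\mu,k)\rangle=F_\mu(xe)(k)\qquad\textrm{for all }x\in\mcA(V,\bar V_\mu).
\end{equation}
It satisfies
\begin{equation}\label{EqPlancherel}
\|e\|^2=\sum_{\mu\in P^+,\ \theta\mu=-\mu}\ \int_{K_\mu}\|\hat e(\mu,k)\|^2\,\delta_\mu(k)\,dk,
\end{equation}
where only finitely many terms are non-zero. The map $e\mapsto\hat e$ extends to a unitary
\[
\mcH(V)\to\bigoplus_\mu V[-\mu]\otimes L^2(K_\mu,\delta_\mu)^\mu
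\]
which carries the action of $\mcA$ to the pointwise action by the $\Pi_{\mu,k}$. Consequently
\[
L^2_q(G_\theta\backslash G)\cong\bigoplus_{\mu\in P^+,\ \theta\mu=-\mu}\ \int^\oplus_{\msC_\mu}\Pi_{\mu,k}\,dk.
\]
\end{Theorem}

\begin{proof}
By \eqref{EqAbstract} and Corollary \ref{CorIsometry}, we have $\mcH(V)=\bigoplus_\mu V[-\mu]\otimes\mcN_\mu$, with $\mu$ as in the statement. By Proposition \ref{PropOnto}, each $J_\mu$ is a $C(T/W_\mu)$-linear unitary, so it also commutes with bounded Borel functions. Hence $\bigoplus_\mu1\otimes J_\mu$ is a unitary which carries the action of $\mcA$ to the pointwise one.

Let $\hat e$ be the image of $e$. Then \eqref{EqPlancherel} holds, and \eqref{EqFourier} is the identity $J_\mu p_\mu(xe)=F_\mu(xe)$. Since $\Pi_{\mu,k}$ is irreducible, the functionals $\eta_\mu^*\Pi_{\mu,k}(x)$ separate the points of $V[-\mu]$. As $\mcA(V,\bar V_\mu)$ has countable dimension, this gives uniqueness.

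Finally, a conjugacy class of $K_\mu$ supports a non-zero function with $f(hkh^{-1})=\mu(h)f(k)$ exactly when it belongs to $\msC_\mu$, and this function is then unique up to a scalar. So $L^2(K_\mu)^\mu$ is the space of square integrable sections of a measurable line bundle over $\msC_\mu$. This gives the last statement.
\end{proof}

\section{Cartan subgroups and the discrete series}

\subsection{The series attached to a Cartan subgroup}

Conjugacy classes of Cartan subgroups of $G_\theta$ correspond to $K$-conjugacy classes of $\theta$-stable maximal tori $T'\subseteq U$. For such a torus let $P'$ be its weight lattice and $W(T')$ its Weyl group in $U$. Let $W(T')^\theta$ be the subgroup of elements commuting with $\theta$, and put
\[
W_K(T')=N_K(T')/(T'\cap K)\subseteq W(T')^\theta.
\]
Let $\Gamma(T')$ be the set of pairs
\[
(\mu,t)\in(1-\theta)P'\times(T'\cap K)
\]
which are \emph{regular}, in the sense that no root $\alpha$ satisfies both $(\alpha,\mu)=0$ and $t^\alpha=1$. Centralizers of elements in Levi subgroups of $U$ are connected. So regularity means that the joint centralizer of $\mu$ and $t$ in $U$ is $T'$. We give $\Gamma(T')$ the product of counting measure and Haar measure, and we define $\Pi_{\mu,t}$ by conjugating $T'$ to $T$.

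\begin{Cor}\label{CorCartan}
With $T'$ running over the $K$-conjugacy classes of $\theta$-stable maximal tori,
\[
L^2_q(G_\theta\backslash G)\cong\bigoplus_{T'}\ \bigl[W(T')^\theta:W_K(T')\bigr]\cdot\int^\oplus_{\Gamma(T')/W(T')^\theta}\Pi_{\mu,t}.
\]
The representations under the integral signs are pairwise inequivalent.
\end{Cor}

\begin{proof}
View weights as elements of $i\mfu$. Each element of the $(-1)$-eigenspace of $\theta$ in $i\mfu$ is $K$-conjugate to a unique dominant element. So the pairs $(\mu,[k])$ in Theorem \ref{TheoMain} label $K$-conjugacy classes of pairs $(\mu,k)$, where $\mu$ is an integral element of this eigenspace and $k\in K$ centralizes $\mu$.

Almost every $k\in K_\mu$ is regular in $L_\mu$. To see this, it suffices to find one regular element in each component. Given $k$, let $Z$ be its centralizer in $L_\mu$, and let $A$ be a maximal torus of $Z\cap K$. The centralizer of $A$ in $Z$ is a maximal torus, as holds for any involution of a compact connected group. So $ka$ is regular for generic $a\in A$.

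For regular $k$, the centralizer of $k$ in $L_\mu$ is a $\theta$-stable maximal torus $T'$, and its centralizer in $K_\mu$ is $T'\cap K$. Hence $[k]\in\msC_\mu$ exactly when $\mu\in(1-\theta)P'$. Two regular pairs in $T'$ are $K$-conjugate exactly when they are $W_K(T')$-conjugate. By Weyl's integration formula for $K_\mu$, the measure class is that of Haar measure on $T'\cap K$. So Theorem \ref{TheoMain} expresses our representation as $\bigoplus_{T'}\int^\oplus_{\Gamma(T')/W_K(T')}\Pi_{\mu,t}$.

Suppose that $(\mu,t)\in\Gamma(T')$ is $U$-conjugate to a point of $\Gamma(T'')$. The conjugation carries $T'$ to $T''$. The involution $\theta$ on $T'$ and the pull-back of $\theta$ on $T''$ differ by an element of $W(T')$, and both send $(\mu,t)$ to $(-\mu,t)$. By regularity they coincide. The corresponding real Cartan subalgebras are then conjugate under $G$, hence under $G_\theta$ \cite{Rot72}. So $T'=T''$, and the two points are conjugate under $W(T')^\theta$. This group acts freely on $\Gamma(T')$, and the corollary follows from Theorem \ref{TheoVY}(2).
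\end{proof}

\begin{Cor}\label{CorDiscrete}
The representation $L^2_q(G_\theta\backslash G)$ has an irreducible subrepresentation if and only if $G_\theta$ is split. In that case its discrete part is the multiplicity free sum of the $\Pi_{\mu,t}$ over the $W$-orbits of regular pairs
\[
(\mu,t)\in2P\times\{t\in T\mid t^2=1\}.
\]
For dominant $\mu$, the mass of such a point in \eqref{EqPlancherel} is
\[
2^{-|I|}\prod_{\alpha\in\Phi^+}\bigl(1-q^{(\alpha,\mu)}t^\alpha\bigr).
\]
\end{Cor}

\begin{proof}
The measure on $\Gamma(T')$ has atoms exactly when $T'\cap K$ is finite, that is, when $\theta$ acts on $P'$ as $-1$. Such a torus exists exactly when $G_\theta$ is split. It is then $K$-conjugate to $T$, and $W_K(T)=W$.

For a regular pair $(\mu,t)$ with $\mu$ dominant, we have $t^\alpha=-1$ for all $\alpha\in\Phi_{S(\mu)}$. Hence $\Ad(t)=-1$ on the Lie algebra of $K_\mu$, whose dimension $d$ is the number of positive roots in $\Phi_{S(\mu)}$. The centralizer of $t$ in $K_\mu$ has order $2^{|I|}$. So the conjugacy class of $t$ has Haar measure $2^{d-|I|}$. Multiplying by $\delta_\mu(t)$ gives the formula.
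\end{proof}

\subsection{The group case}\label{SecGroup}

Let $U=U_1\times U_1$, with $\theta$ exchanging the factors. In Satake position $\theta$ is the flip composed with a Chevalley involution. The relevant weights are $\mu=(\mu_1,\mu_1)$. The group $K_\mu\cong L_{\mu_1}$ is connected, so $\mu$ is trivial on it, and its maximal torus consists of the elements $(t,t^{-1})$. By Weyl's integration formula, the measure in \eqref{EqPlancherel} becomes
\[
\frac1{|W_{\mu_1}|}\prod_{\alpha>0}\bigl|1-q^{(\alpha,\mu_1)}t^\alpha\bigr|^2\,dt,
\]
where the product runs over the positive roots of $U_1$. Up to a normalizing factor depending only on $\mu_1$, this is the Plancherel measure of the complex quantum group found in \cite{VY23}.

\end{document}
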